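# Strong approximation for sums of five cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $n$, we prove that the equation $x_1^3+\dots+x_5^3=n$ satisfies strong approximation: its integer solutions are dense in its solutions over $\prod_p\mathbb Z_p$. We also prove that every cubic polynomial with integer coefficients takes infinitely many values which are sums of four integer cubes.

## §0 Introduction

Which integers are sums of $N$ cubes of integers, of either sign, is an old question. A finer question is whether the cubes can be taken in prescribed residue classes whenever there is no $p$-adic obstruction. In other words, one asks whether the integer solutions of

$$x_1^3+\dots+x_N^3=n$$

are dense in the solutions over $\prod_p\mathbb Z_p$. This is the problem of strong approximation, away from the real place.

For $N=3$ the answer is negative in general, because of cubic reciprocity ([Ca], [CW]). For $N=4$ a positive answer would show that every integer is a sum of four cubes, which is known for $n\not\equiv\pm4 \pmod 9$ ([D]) and is open in general.

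In this paper, we show that the answer is positive for $N=5$, and hence for all $N\ge5$, for every $n$ (Corollary 4.1). No unproved hypothesis is used. Concretely, if $r_1,\dots,r_5,M$ have no common factor and $\sum r_i^3\equiv n\pmod{3M}$, then $n=\sum x_i^3$ with $x_i\equiv r_i\pmod M$ (Corollary 4.2).

The number five is critical for the following reason. The identity $(a+u)^3+(a-u)^3=2a^3+6au^2$ trades two cubes for one square. If $N\ge6$, it fibres the hypersurface into affine quadrics of dimension at least two, and the problem comes within the range of fibration methods such as [CH]. The circle method needs more variables (see [Va] for seven and eight cubes). If $N=5$, the identity gives only affine conics, which do not satisfy strong approximation and whose integral points are governed by class groups.

A useful fact is that affine quadric surfaces still map to the hypersurface, although not linearly. Once $x_1+x_2$ is fixed, the equation takes the form $u^2=f(y)$, where $f$ is a cubic polynomial in three variables. In §1, we use the second order Taylor expansion of $\sqrt f$ at a point $x$ to define a map $\phi_x$ from the tangent space to the hypersurface. Its only denominator is a ternary quadratic form. In §2, we show that the images of these maps are dense in the $p$-adic points, up to a permutation of the coordinates when $p=3$ (Theorem 2.1).

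In §3, we choose a rational point $x$ so that the image of $\phi_x$ has the required local points at all primes at once. The point $x$ has denominators which we cannot control. The main step is to arrange that the image contains $p$-integral points also at the primes dividing them. Strong approximation for the quadric then gives an integer solution (Theorem 3.1).

Theorem 3.1 holds with the fifth cube replaced by any cubic polynomial. From this we deduce that every cubic $P\in\mathbb Z[t]$ takes infinitely many values which are sums of four cubes, even if all its values are $\pm4\pmod 9$ (Corollary 4.3). In particular, $x_1^3+x_2^3+x_3^3+x_4^3+Mt^3$ represents every integer, for every $M\neq0$. We do not settle the case $N=4$.

The image of $\phi_x$ is the two-dimensional analog of Manin's rational curve with a triple point on a del Pezzo surface of degree two ([Ma], [STV]). Related expansions are used to produce infinitely many integer solutions of cubic equations in [Mo] and [GA]. The plan of deducing strong approximation from weak approximation on a space of auxiliary subvarieties appears in [CZ], for affine lines over function fields. For two squares and a power, [G] obtains approximation theorems assuming Schinzel's hypothesis. For positive cubes, [BKW] represents values of cubic polynomials by six cubes and values of quadratic polynomials by five.

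## §1 A quadric attached to a point

In this paper, $P\in\mathbb Q[t]$ is a polynomial of degree 3 and $X\subset\mathbb A^5$ is defined by

$$x_1^3+x_2^3+x_3^3+x_4^3=P(t).$$

We write $X(\mathbb Z_p)=X(\mathbb Q_p)\cap\mathbb Z_p^5$. Putting $x_1=a+u$, $x_2=a-u$, $x_3=b+v$, $x_4=b-v$, the equation becomes

$$6au^2+6bv^2=g(b,t),\qquad g(b,t):=P(t)-2a^3-2b^3.$$

For odd $p$, integrality can be tested in these coordinates. If $a\ne0$, the fibre $X_a$ of the function $a$ is given by

$$u^2=f(y),\qquad y=(v,b,t),\qquad f(y):=\frac{g(b,t)}{6a}-\frac ba v^2 .$$

Let $X^\circ\subset X$ be the open set where $a\neq0$ and $X_a$ is smooth. Let $k$ be a field of characteristic 0 and $x=(a,u,y)\in X^\circ(k)$. Write

$$f(y+s\xi)=u^2+f_1(\xi)s+f_2(\xi)s^2+f_3(\xi)s^3 .$$

The tangent space of $X_a$ at $x$ is the three-dimensional space

$$T_x=\{w=(\eta,\xi)\in k\times k^3 \mid 2u\eta=f_1(\xi)\}.$$

We define a quadratic form and a cubic form on it by

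$$q=q_x(w):=f_2(\xi)-\eta^2,\qquad \gamma=\gamma_x(w):=uf_3(\xi)-\eta\, q_x(w).$$

**Proposition 1.1.** *If $q_x(w)\ne0$, the point*

$$\phi_x(w):=\Bigl(a,\ \ u+\frac{4u\gamma}{q^2}\,\eta+\frac{8u\gamma^2}{q^3},\ \ y+\frac{4u\gamma}{q^2}\,\xi\Bigr)$$

*lies on $X_a$. It is unchanged when $w$ is multiplied by a nonzero scalar.*

*Proof.* The second assertion is clear. If $u=0$, then $\phi_x(w)=x$. Otherwise let $\beta=q/2u$ and $h(s)=u+\eta s+\beta s^2$. Then

$$f(y+s\xi)-h(s)^2=s^3\bigl(\gamma/u-\beta^2s\bigr).$$

The fourth root of this polynomial is $s=4u\gamma/q^2$, and $\phi_x(w)=(a,h(s),y+s\xi)$ for this $s$. ∎

We shall often read the construction backwards, starting from the image point.

**Lemma 1.2.** *Fix $a\neq0$. Let $y',\xi\in k^3$, $R\in k$ and $h(s)=u'+\eta s+\beta s^2\in k[s]$, with $\beta h(R)\neq0$. Write $f(y'+s\xi)=\sum F_is^i$ and assume*

$$
\begin{aligned}
&(\mathrm E_0)\quad F_0=u'^2, &&(\mathrm E_1)\quad F_1=2u'\eta+\beta^2R^3,\\
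&(\mathrm E_2)\quad F_2=\eta^2+2u'\beta-3\beta^2R^2,\qquad &&(\mathrm E_3)\quad F_3=2\eta\beta+3\beta^2R .
\end{aligned}
$$

*Then $x=(a,h(R),y'+R\xi)$ lies in $X^\circ(k)$, and $w=(h'(R),\xi)$ lies in $T_x$. Moreover $q_x(w)=2\beta h(R)$ and $\phi_x(w)=(a,u',y')$.*

*If $R\ne0$, the condition $(\mathrm E_3)$ may be replaced by $f(y'+R\xi)=h(R)^2$.*

*Proof.* The four conditions say that $f(y'+s\xi)-h(s)^2=-\beta^2s(s-R)^3$. After translating $s$ by $R$, this is the situation in the proof above. If only $(\mathrm E_0)$, $(\mathrm E_1)$ and $(\mathrm E_2)$ are assumed, the two sides differ by a constant multiple of $s^3$, so it suffices that they agree at $s=R\ne0$. ∎

**Definition 1.3.** A point of $X(\mathbb Q_p)$ is *accessible* if it is a $p$-adic limit of points $\phi_x(w)$ with $x\in X^\circ(\mathbb Q_p)$, $w\in T_x$ and $q_x(w)\neq0$.

**Proposition 1.4.** *Let $x=(a,u,v,b,t)\in X(\mathbb Q_p)$ with $abu\ne0$, and let $\tau=\sqrt{-b/a}$. Then $x$ is accessible in each of the following cases.*

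*(1) $\tau\in\mathbb Q_p$.*

*(2) $\tau\notin\mathbb Q_p$, and $(u+v\tau)/(u-v\tau)$ is the cube of an element of norm 1 in $\mathbb Q_p(\tau)$.*

*(3) $\gamma_x(w)=0$ and $q_x(w)\ne0$ for some $w\in T_x$.*

*Proof.* (1) We apply Lemma 1.2 with $(u',y')=(u,y)$, $\xi=(1,\varepsilon,0)$, $R=\kappa/\lambda^2$ and $\beta=\lambda^3/\kappa$. Condition $(\mathrm E_0)$ holds, and the others read

$$F_3=\frac{2\eta\lambda^3+3\lambda^4}{\kappa},\qquad F_2=\eta^2+\frac{2u\lambda^3}{\kappa}-3\lambda^2,\qquad F_1=2u\eta+\kappa .$$

Here $F_3=-(3\varepsilon+\varepsilon^3)/3a$, and at $\varepsilon=0$ we have $F_2=\tau^2$ and $F_1=2\tau^2v$. So for $\lambda=0$ there is the solution

$$(\varepsilon,\eta,\kappa)=(0,\ \tau,\ 2\tau(\tau v-u)),$$

and we choose the sign of $\tau$ so that $\kappa\ne0$. The Jacobian matrix with respect to $(\varepsilon,\eta,\kappa)$ is triangular and invertible there. Hence the solution extends to all small $\lambda$. For small $\lambda\neq0$ we have $h(R)=u+\eta\kappa/\lambda^2+\kappa/\lambda\ne0$, and Lemma 1.2 applies.

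(2) Let $\zeta=u+v\tau$, $G=\zeta\bar\zeta$ and $\zeta/\bar\zeta=\theta^3$ with $\theta\bar\theta=1$. Write $\bar\zeta\theta=u_0+v_0\tau$. Then $x_0=(a,u_0,v_0,b,t)$ lies in $X^\circ(\mathbb Q_p)$. For the tangent vector at $x_0$ given by $\eta=\tau^2v_0$ and $\xi=(u_0,0,0)$, we have $q=\tau^2G$ and $\gamma=-\tau^4v_0G$. By Proposition 1.1, its image $(a,u',v',b,t)$ under $\phi_{x_0}$ satisfies

$$u'+v'\tau=(u_0-v_0\tau)^3/G=\zeta^3\theta^{-3}/G=\zeta .$$

Thus the image is $x$.

(3) In this case $\phi_x(w)=x$. ∎

## §2 Case $P(t)=n-t^3$

In this section, we put $x_5=t$, so that $X$ is given by $\sum_{i=1}^5x_i^3=n$ with $n\in\mathbb Q$.

**Theorem 2.1.** *If $p\ne3$, every point of $X(\mathbb Q_p)$ is accessible. Every point of $X(\mathbb Q_3)$ becomes accessible after a permutation of $x_1,\dots,x_5$.*

*Proof.* The accessible points form a closed set, and the points at which $x_1^2,\dots,x_5^2$ are pairwise distinct are dense. So it suffices to consider such a point $x$.

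The construction of §1 does not depend on the linear coordinates chosen for $y$. We use $(y_1,y_2,y_3)=(x_3,x_4,x_5)$, so that $f=(n-2a^3-\sum y_i^3)/6a$. By symmetry, Proposition 1.4 can be applied with any two of the $y_i$ in the place of $x_3,x_4$. Put

$$d=(x_1+x_2)(x_1-x_2)^2=8au^2,\qquad d_{ij}=(y_i+y_j)(y_i-y_j)^2,$$

$$A=\sum\xi_i^3,\qquad B=\sum y_i\xi_i^2,\qquad C=\sum y_i^2\xi_i .$$

Eliminating $\eta=-C/4au$, we obtain $q_x=-Q/2ad$ and $\gamma_x=-\Gamma/48a^2ud$, where

$$Q=dB+C^2,\qquad \Gamma=d^2A+6CQ .$$

We claim that each of the following conditions implies that $x$ is accessible.

(a) $-(x_1+x_2)(y_i+y_j)$ is a square in $\mathbb Q_p$ for some $i\neq j$.

(b) Either $p\equiv1\pmod3$, or $p\ne3$ and $|d|\neq|d_{ij}|$ for some $i\ne j$.

(c) The plane cubic $\Gamma=0$ has a smooth $\mathbb Q_p$-point.

Case (a) is Proposition 1.4 (1).

For (b), we may assume $\tau\notin\mathbb Q_p$ and use Proposition 1.4 (2). The elements of norm 1 which are congruent to 1 form a pro-$p$ group, so they are cubes. If $p\equiv1\pmod 3$, this subgroup has index $p+1$ or $2$, which is prime to 3, so all elements of norm 1 are cubes. If $|d|\ne|d_{ij}|$, then $|u|\neq|v\tau|$, so $(u+v\tau)/(u-v\tau)$ is congruent to $\pm1$ and is a cube.

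For (c), the cubic has infinitely many $\mathbb Q_p$-points. The locus $\Gamma=Q=0$ is the same as $A=Q=0$. It is finite, because $A$ is absolutely irreducible and $Q\neq0$ (the rank of $B$ is at least 2). So Proposition 1.4 (3) applies.

Conditions (a), (b) and (c) are unchanged when $(x_1,\dots,x_5)$ is multiplied by a scalar. We may therefore normalize this vector as we like in checking them.

Next we observe that (c) follows from the condition

(d) $p$ is odd, $|d|<1$, and two of the $y_i$ are units congruent modulo $p$.

In fact, let these be $y_1,y_2$ and put $\xi=(1,(dz-y_1^2)/y_2^2,0)$. Then $C=dz$ and $\xi_2\in-1+p\mathbb Z_p[z]$. Hence $A/3\in p\mathbb Z_p[z]$, also when $p=3$, and

$$\Gamma/3d^2=A/3+2z(B+dz^2)\equiv4y_1z\pmod p .$$

This polynomial has a simple root in $\mathbb Z_p$, which gives (c).

It remains to treat the primes $p\not\equiv1\pmod 3$.

*Case $p=3$.* Normalize by $\max|x_i|=1$. If all $x_i$ are units, we permute them so that $y_1\equiv y_2\pmod 3$, and (d) holds.

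Otherwise we may assume $x_1\equiv1$ and $x_2\equiv0$, so that $d\equiv1$. If $y_i+y_j\equiv-1$ for some $i\neq j$, then (a) holds. If not, after permuting the $y_i$ we have either $y_1\equiv y_2\equiv0$, or $y_1\equiv y_2\equiv-1$ and $y_3\not\equiv0$. For $\xi=(1,-1-z,z)$,

$$\Gamma/3=-d^2z(1+z)+2C(dB+C^2).$$

Modulo 3, the last term is a multiple of $z^3$ in the first case and is zero in the second. So $z=0$ is a simple root modulo 3, and (c) holds.

*Case $p=2$.* Normalize by $\max|y_i|=1$. We show that the three numbers $|d_{ij}|$ are not all equal, which gives (b).

If some $y_i$ is even, then one $d_{ij}$ is odd and another is even. So assume that all $y_i$ are odd, with $y_1\equiv y_2\pmod4$.

If $y_3\equiv y_1\pmod 4$, then $\operatorname{ord}d_{ij}=1+2\operatorname{ord}(y_i-y_j)$, and the three differences cannot have the same order in $\mathbb Z_2$.

If $y_3\equiv-y_1\pmod4$, then $\operatorname{ord}d_{i3}=2+\operatorname{ord}(y_i+y_3)$ for $i=1,2$. If both are equal to $2+e$, then $\operatorname{ord}(y_1-y_2)>e$, and $\operatorname{ord}d_{12}\ge2e+3>2+e$.

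*Case $p\equiv2\pmod3$, $p\geq5$.* Normalize by $\max|y_i|=1$. By (b), we may assume $|d|=|d_{ij}|$ for all $i\ne j$. If $|d|<1$, all $y_i^2$ are congruent modulo $p$, and (d) holds. If $|d|=1$, the $y_i^2$ are pairwise distinct modulo $p$. Then (c) follows from Hensel's lemma and the following:

**Lemma 2.2.** *Let $p\equiv2\pmod 3$, $p\geq5$, $d\in\mathbb F_p^\times$ and $y\in\mathbb F_p^3$, with $y_1^2,y_2^2,y_3^2$ pairwise distinct. Then $\Gamma=0$ has a smooth $\mathbb F_p$-point.*

*Proof.* Since $A$ is irreducible, $\Gamma$ is not zero. A plane cubic over $\mathbb F_p$ has a smooth rational point if it is absolutely irreducible, or if it contains a rational line with multiplicity one. So, assuming the contrary, $\Gamma=0$ is a triple line or the union of three conjugate lines.

On the line $C=0$ we have $\Gamma=d^2A$. This restriction is not a multiple of a cube. For otherwise $C=0$ would be a rational flex tangent $\xi_i+\xi_j=0$ of $A=0$, whereas the coefficients of $C$ are pairwise distinct. Therefore there are three conjugate lines, and the three points of $A=C=0$ have degree 3 over $\mathbb F_p$. In particular $\alpha:=A(y)=C(y)$ is not zero.

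Write $\xi=zy+\xi'$ with $C(\xi')=0$, and put $A'=A(\xi')$, $B'=B(\xi')$. Then

$$A=\alpha z^3+3zB'+A',$$

$$\Gamma=\alpha(d^2+6d\alpha+6\alpha^2)z^3+3d(d+2\alpha)zB'+d^2A'.$$

Suppose that the three lines pass through $y$. Then the first two terms of $\Gamma$ vanish. The vanishing of the first forces $d\ne-2\alpha$, so $B'=0$.

Otherwise none of the lines passes through $y$. Then $\Gamma$ is a multiple of $\prod(z+m_i)$, where the $m_i$ are pairwise independent linear forms in $\xi'$ with $m_1+m_2+m_3=0$.

In both cases we can write, over $\overline{\mathbb F}_p$,

$$A=\alpha z^3+\mu z\sum_{i<j}m_im_j+\nu\, m_1m_2m_3,\qquad m_1+m_2+m_3=0 .$$

With $r=(m_1-m_2)/2$, this is $-(\mu z+\nu m_3)r^2$ plus a cubic form in $z$ and $m_3$. Hence the point $z=m_3=0$, which lies on $C=0$, is a flex of $A=0$. But all flexes of the Fermat cubic are defined over $\mathbb F_{p^2}$, a contradiction. ∎

This completes the proof of Theorem 2.1. ∎

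## §3 Approximation of accessible points

In this section, $P$ is again arbitrary. We prove the following:

**Theorem 3.1.** *For each prime $p$, let $W_p\subset X(\mathbb Q_p)$ be an open set containing an accessible point. Assume that $W_p=X(\mathbb Z_p)$ for almost all $p$. Then some point of $X(\mathbb Q)$ lies in every $W_p$.*

We use two approximation theorems. The first is due to Colliot-Thélène, Sansuc and Swinnerton-Dyer.

**Proposition 3.2** ([CSS], Theorem B)**.** *Let $e\in\mathbb Q^\times$ and let $G\in\mathbb Q[t]$ be an irreducible cubic. Then the surface $Y:u^2-ev^2=G(t)$ satisfies weak approximation: $Y(\mathbb Q)$ is dense in $Y(\mathbb R)\times\prod_{p\in S}Y(\mathbb Q_p)$ for every finite set $S$ of primes.*

The second is a classical case of strong approximation for quadrics (see [CX] for the general theory). We recall the proof, since the signs matter. Let $\mathbf A_f$ denote the finite adèles of $\mathbb Q$.

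**Proposition 3.3.** *Let $q$ be a ternary quadratic form over $\mathbb Q$ of signature $(+,-,-)$, let $c$ be a positive rational number, and let $V$ be the affine quadric $q=c$. Then $V(\mathbb Q)$ is dense in $V(\mathbf A_f)$.*

*Proof.* We may assume $V(\mathbf A_f)\neq\emptyset$. Then there is a point $w_0\in V(\mathbb Q)$ by the Hasse–Minkowski theorem. We have $SO(q)=H^\times/\mathbb G_m$ for a quaternion algebra $H$ which splits over $\mathbb R$. The stabilizer of $w_0$ in $H^\times$ is $L^\times$, where $L$ is a quadratic field. It is imaginary, since $w_0^\perp$ is definite.

By Witt's theorem, and its integral form at almost all primes, every point of $V(\mathbf A_f)$ is $hw_0$ for some $h\in(H\otimes\mathbf A_f)^\times$. Since $L$ is imaginary, class field theory gives

$$\mathbf A_f^\times=\mathbb Q^\times\cdot N\bigl((L\otimes\mathbf A_f)^\times\bigr).$$

Every element of $\mathbb Q^\times$ is a reduced norm from $H$ ([Vi], III.4.1). So $h=h_0h_1l$, with $h_0\in H^\times$, $h_1$ of reduced norm 1 and $l\in(L\otimes\mathbf A_f)^\times$. Finally, $h_1$ is a limit of elements of $H$ of reduced norm 1, by the strong approximation theorem of Eichler and Kneser ([Vi], III.4.3). ∎

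We want to apply this to $q_x$ for a suitable $x\in X^\circ(\mathbb Q)$. The local conditions on $x$ are as follows.

**Definition 3.4.** For $c\in\mathbb Q_p^\times$ and an open set $W\subset X(\mathbb Q_p)$, let

$$\Omega_p(c,W)=\{x\in X^\circ(\mathbb Q_p)\mid q_x(w)\in c\,\mathbb Q_p^{\times2}\text{ and }\phi_x(w)\in W\text{ for some }w\in T_x\}.$$

We write $\Omega_p(c)$ when $W=X(\mathbb Z_p)$. Let $\Omega_\infty$ be the set of $x\in X^\circ(\mathbb R)$ for which $q_x$ has signature $(+,-,-)$.

These sets are open, since the $T_x$ form a vector bundle on $X^\circ$.

We say that $p$ is *good* if $P$ has coefficients in $\mathbb Z_p$, its leading coefficient is a unit, and $p\ge p_0$. Here $p_0\geq11$ is an absolute constant, large enough for our uses of the Lang–Weil estimate ([LW]): an absolutely irreducible affine curve of bounded degree in $\mathbb A^2$ or $\mathbb A^3$ over $\mathbb F_p$ has $p+O(\sqrt p)$ rational points.

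Put $\Phi=6au^2+6bv^2+2b^3-P(t)$, regarded as a function of $(u,v,b,t)$. Then $T_x=\ker d\Phi$, and $-12a\,q_x$ is the restriction to $T_x$ of the Hessian form of $\Phi$.

We first treat integral points $x$.

**Lemma 3.5.** *Let $p$ be good, $x\in X(\mathbb Z_p)$ and $a,c\in\mathbb Z_p^\times$. Assume that one of*

$$\Delta_1=b\,(2gP''-P'^2),\qquad \Delta_2=(b^2-v^2)(2g+3b^3-3bv^2)$$

*is a unit at $x$. Then $x\in X^\circ(\mathbb Q_p)$, and there is $w\in T_x\cap\mathbb Z_p^4$ with $q_x(w)=c$. For every such $w$ we have $\phi_x(w)\in X(\mathbb Z_p)$. In particular $x\in\Omega_p(c)$.*

*Proof.* With $b$ fixed and variables $(u,v,t)$, the gradient of $\Phi$ is $(12au,12bv,-P')$ and its Hessian is $\operatorname{diag}(12a,12b,-P'')$. The Hessian bordered by the gradient has determinant $144a\Delta_1$.

With $t$ fixed and variables $(u,x_3,x_4)$, the gradient is $(12au,3x_3^2,3x_4^2)$ and the Hessian is $\operatorname{diag}(12a,6x_3,6x_4)$. The bordered determinant is $-432a\Delta_2$.

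So $d\Phi\ne0$, and $T_x\cap\mathbb Z_p^4$ contains a lattice of rank 2 on which $q_x$ is unimodular. Such a lattice represents every unit. The integrality of $\phi_x(w)$ follows from the formula in Proposition 1.1. ∎

The next lemma removes denominators.

**Lemma 3.6.** *Let $p$ be good, and let $x=(a,u,v,b,t)\in X(\mathbb Q_p)$ satisfy*

$$|a|=1,\qquad |u|=|v|>\max(1,|b|,|t|).$$

*Put $\rho=u/v$. Let $\beta\in\mathbb Q_p^\times$ and $\kappa=\beta^2v^3$. Then $x\in\Omega_p(2u\beta)$ in each of the following cases.*

*(1) $|\kappa|=1$.*

*(2) $|\kappa|<1$, and the cubic $g(-a\rho^2,\,\cdot\,)$ has a simple root in $\mathbb F_p$.*

*In particular, if such a root exists, then $x\in\Omega_p(c)$ for every $c\in\mathbb Q_p^\times$.*

*Proof.* We apply Lemma 1.2, with unknowns $u',\eta\in\mathbb Z_p$ and $y'=(v',b',t')\in\mathbb Z_p^3$, and with

$$R=v-v',\qquad \xi=(y-y')/R .$$

By the last sentence of that lemma, it suffices to solve $(\mathrm E_0)$, $(\mathrm E_1)$, $(\mathrm E_2)$ and $h(R)=u$. We write the last equation as

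$$\eta+u'/R+\beta R=u/R .$$

We have $|\beta v|^2=|\kappa/v|<1$. So all terms of the four equations are polynomials over $\mathbb Z_p$ in the unknowns and in $(1-v'/v)^{-1}$. Modulo $p$, we have identically

$$\xi\equiv(1,0,0),\qquad 1/R\equiv\beta\equiv\beta R\equiv0,\qquad \beta^2R^3\equiv\kappa,\qquad u/R\equiv\rho .$$

Hence the system reduces to

$$\eta=\rho,\qquad -\frac{b'}a=\eta^2,\qquad -\frac{2b'v'}a=2u'\eta+\kappa,\qquad u'^2+\frac{b'}av'^2=\frac{g(b',t')}{6a}.$$

In the coordinates $\mu=u'-\rho v'$ and $\nu=u'+\rho v'$, this is equivalent to

$$\eta=\rho,\qquad b'=-a\rho^2,\qquad \mu=-\kappa/2\rho,\qquad 6a\mu\nu=g(-a\rho^2,t').$$

In case (1), we take $t'=0$ and solve for $\nu$. In case (2), we take $\nu=0$ and let $t'$ be the simple root. The Jacobian has rank 4 in both cases, so the solution lifts to $\mathbb Z_p$.

For the last assertion, take $\beta$ small in the square class of $2uc$. ∎

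With these lemmas we can find points of $\Omega_p(c)$ with some coordinates prescribed.

**Lemma 3.7.** *Let $p$ be good and $c\in\mathbb Q_p^\times$.*

*(1) Any nonzero $a\in\mathbb Z_p$ is the $a$-coordinate of a point of $\Omega_p(-1)$.*

*(2) If $a,c$ are units and $b\in p\mathbb Z_p$, then $\Omega_p(c)$ has a point with these $a,b$.*

*(3) If $a,b$ are units, $-ab$ is a square and $t\in\mathbb Q_p$, then $\Omega_p(c)$ has a point with these $a,b,t$.*

*(4) Let $a,b,c$ be units, $t\in\mathbb Q_p$, and let $P-2a^3$ be separable modulo $p$. If the conic $6au^2+6bv^2=g(b,t)$ has a $\mathbb Q_p$-point, then it has one in $\Omega_p(c)$.*

*Proof.* (1) Choose $t\in\mathbb Z_p$ so that $P(t)-2a^3$ is a unit. By the Lang–Weil estimate and Hensel's lemma, this unit is $x_3^3+x_4^3$ with $x_3,x_4\in\mathbb Z_p$. This gives an integral point $x$ of $X^\circ$ with $u=0$. For $\eta=1$ and $\xi=0$ we have $q_x(w)=-1$ and $\phi_x(w)=x$.

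(2) Put $v=1$. In the same way, the equation $6au^2=g(b,t)-6b$ has a solution with $t\in\mathbb Z_p$ and $u\in\mathbb Z_p^\times$. Then $\Delta_2\equiv-12au^2$ is a unit, and Lemma 3.5 applies.

(3) Let $\tau^2=-b/a$. For small $\lambda\neq0$, there is a point with $v=\lambda^{-2}$ and $u=\rho v$, where $\rho$ is the square root of $\tau^2+\lambda^4g(b,t)/6a$ near $\tau$. Lemma 3.6 (1) with $\beta=\lambda^3$ shows that it lies in $\Omega_p(2\rho\lambda)$. It suffices to take $\lambda$ in the square class of $2\tau c$.

(4) By (3), we may assume that $-ab$ is not a square.

First let $t\in\mathbb Z_p$. Then all points of the conic are integral. If $g(b,t)\equiv0$, then $v\equiv0$ and $\Delta_2\equiv3b^5$ is a unit. If $g(b,t)$ is a unit, the conic has $p+1$ points modulo $p$. All of them lift, and at most 8 of them satisfy $\Delta_2\equiv0$. In either case Lemma 3.5 applies.

Now let $|t|>1$. Since the conic has a point, we can write $g(b,t)/6a=e\pi^2$ with $e$ a unit and $\pi\in\mathbb Q_p$, $|\pi|=|t|^{3/2}$. Consider the curve over $\mathbb F_p$, with coordinates $(\rho,\sigma,t')$, given by

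$$\rho^2+b/a=e\sigma^2,\qquad P(t')-2a^3+2a^3\rho^6=0 .$$

The second polynomial is absolutely irreducible by Eisenstein's criterion, as $P-2a^3$ is separable. So the two equations define absolutely irreducible covers of the $\rho$-line, of degrees 2 and 3. Since these degrees are coprime, the curve is absolutely irreducible. It therefore has an $\mathbb F_p$-point with $\rho\sigma P'(t')\ne0$.

Lift $(\rho,\sigma)$ to a solution of the first equation in $\mathbb Z_p$, and put $v=\pi/\sigma$, $u=\rho v$. This point lies on the conic, and $|u|=|v|>|t|$. The second equation says that $t'$ is a simple root of $g(-a\rho^2,\,\cdot\,)$ modulo $p$. So Lemma 3.6 applies. ∎

**Lemma 3.8.** *For any $a,b>0$, the set $\Omega_\infty$ has a point with these $a,b$.*

*Proof.* Take $|t|$ large, with the sign for which $P(t)>0$. Then $g>0$ and $2gP''-P'^2>0$. Put $v=0$ and $u=\sqrt{g/6a}$. The Hessian of $\Phi$ in $(u,v,b,t)$ is $\operatorname{diag}(12a,12b,12b,-P'')$. It is positive definite on the plane $dt=0$ in $T_x$. On the tangent vector $(P'/12au,0,0,1)$, it takes the negative value $(P'^2-2gP'')/2g$. So its signature on $T_x$ is $(+,+,-)$, and $q_x$ has the opposite signature. ∎

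*Proof of Theorem 3.1.* We choose $a$, $c$, $b$, $t$ and $(u,v)$ in this order, enlarging a finite set of primes as we go.

*Step 1: choice of $a$ and $c$.* Let $S_0$ be a finite set containing the primes which are not good and those for which $W_p\ne X(\mathbb Z_p)$. For $p\in S_0$, the hypothesis gives $c_p$ with $\Omega_p(c_p,W_p)\ne\emptyset$.

The function $a$ is a submersion on $X^\circ$. Hence there is a positive rational number $a$, integral outside $S_0$, such that $X_a$ meets all these sets and $P-2a^3$ is separable. Let $S_1$ consist of $S_0$ and the primes at which $a$ is not a unit, and put $c_p=-1$ for $p\in S_1\setminus S_0$.

Choose a positive rational number $c$ lying in $c_p\mathbb Q_p^{\times2}$ for all $p\in S_1$. From now on, write $\Omega_p=\Omega_p(c,W_p)$. Let $S_2$ consist of $S_1$ and the primes at which $c$ or the discriminant of $P-2a^3$ is not a unit.

Then $X_a$ meets $\Omega_p$ for every $p\in S_2$. For $p\in S_1\setminus S_0$ this is Lemma 3.7 (1). For $p\in S_2\setminus S_1$ it is Lemma 3.7 (3) with $b=-a$.

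*Step 2: choice of $b$.* For $p\in S_2$, the set $X_a\cap\Omega_p$ contains points with $u\ne0$, and $b$ is a submersion on $X_a$ at such points. So there is an infinite arithmetic progression of positive rational numbers $b$, integral outside $S_2$, each of which is the $b$-coordinate of a point of $X_a\cap\Omega_p$ for every $p\in S_2$.

If $b$ is regarded as a variable, the cubic $g(b,\,\cdot\,)$ is irreducible over $\mathbb Q(b)$, by Eisenstein's criterion as above. Its discriminant $D(b)$ has degree 6 and a negative leading coefficient. Thus none of $D(b)$, $-ab$ and $-abD(b)$ is a square in $\mathbb Q(b)$.

By Hilbert's irreducibility theorem, we can fix $b$ in the progression so that $g(b,\,\cdot\,)$ has Galois group $\mathfrak S_3$ over the imaginary quadratic field

$$K=\mathbb Q(\tau),\qquad \tau=\sqrt{-b/a}.$$

Let $Y\subset X^\circ$ be the smooth surface $6au^2+6bv^2=g(b,t)$ with these $a,b$. Let $S$ consist of $S_2$ and the primes at which $b$ is not a unit. By Lemma 3.7 (2) and Lemma 3.8, $Y$ meets $\Omega_p$ for all $p\in S\cup\{\infty\}$.

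*Step 3: choice of $t$.* By Proposition 3.2, there is a point $(u_1,v_1,t)\in Y(\mathbb Q)$ which lies in $\Omega_p$ for all $p\in S\cup\{\infty\}$ and has $\Delta_1\ne0$. We fix this $t$, and denote by $Z$ the conic $6au^2+6bv^2=g(b,t)$. Note that $g(b,t)\neq0$, and that $\Delta_1$ is constant on $Z$.

Let $\Sigma$ consist of $S$ and the primes at which $(u_1,v_1,t)$ is not integral or one of $g(b,t)$, $\Delta_1$ is not a unit. By Lemma 3.7 (4), $Z$ meets $\Omega_p$ also for $p\in\Sigma\setminus S$.

*Step 4: choice of $(u,v)$.* We identify a point of $Z$ with $u+v\tau$, and put $\zeta_1=u_1+v_1\tau$. By Hilbert's Theorem 90, for each $p\in\Sigma$ there is $\alpha_p\in(K\otimes\mathbb Q_p)^\times$ with $\zeta_1\alpha_p/\bar\alpha_p\in\Omega_p$.

Take $\alpha_0\in K^\times$ close to all $\alpha_p$. Take a power $\mathfrak m$ of $\prod_{p\in\Sigma}p$ so large that $\zeta_1\alpha/\bar\alpha\in\Omega_p$ for all $p\in\Sigma$ whenever $\alpha/\alpha_0\equiv1\pmod{\mathfrak m}$. Let $\mathfrak a$ be the part of the fractional ideal $(\alpha_0)$ prime to $\Sigma$.

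Let $E$ be the ray class field of $K$ modulo $\mathfrak m$, and $F$ the splitting field of $g(b,\,\cdot\,)$ over $K$. Since $E\cap F$ is abelian over $K$, it is contained in the quadratic subextension of $F/K$. Hence the Artin symbol of $\mathfrak a$ extends to an element of $\operatorname{Gal}(EF/K)$ which acts on $F$ as the identity or as a transposition.

By Chebotarev's theorem, there is a prime $\ell\notin\Sigma$ which splits as $\mathfrak l\bar{\mathfrak l}$ in $K$, such that $\mathfrak l$ is in the ray class of $\mathfrak a$ and $g(b,\,\cdot\,)$ has a simple root in $\mathbb F_\ell$. So there is $\alpha\in K^\times$ with $\alpha/\alpha_0\equiv1\pmod{\mathfrak m}$ whose divisor outside $\Sigma$ is $\mathfrak l$.

Let $\varpi\equiv1\pmod{\mathfrak m}$ generate a positive power of $\mathfrak l$. Since $\varpi/\bar\varpi$ is not a root of unity, its positive powers are dense in the unit circle. After multiplying $\alpha$ by a positive power of $\varpi$, the point

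$$x:=\zeta_1\alpha/\bar\alpha\in Z(\mathbb Q)$$

therefore lies in $\Omega_p$ for all $p\in\Sigma\cup\{\infty\}$.

At $\ell$, the two numbers $u\pm v\tau$ have absolute values $\ell^{r}$ and $\ell^{-r}$ in some order, with $r\geq1$. Hence $|u|=|v|>1$ and $-a(u/v)^2\equiv b\pmod\ell$. Since $b$ and $t$ are integral at $\ell$, Lemma 3.6 gives $x\in\Omega_\ell$.

At every prime outside $\Sigma\cup\{\ell\}$, the point $x$ is integral, and $a$, $c$ and $\Delta_1$ are units.

*Step 5: conclusion.* Let $V\subset T_x$ be the quadric $q_x=c$. For $p\in\Sigma\cup\{\ell\}$, put

$$U_p=\{w\in V(\mathbb Q_p)\mid\phi_x(w)\in W_p\}.$$

This set is open. It is nonempty because $x\in\Omega_p$ and $\phi_x$ is invariant under scaling. For the other primes, put $U_p=V(\mathbb Q_p)\cap\mathbb Z_p^4$. By Lemma 3.5, this set is nonempty and $\phi_x$ maps it into $X(\mathbb Z_p)=W_p$.

Thus $\prod U_p$ is a nonempty open subset of $V(\mathbf A_f)$. Since $x\in\Omega_\infty$ and $c>0$, Proposition 3.3 shows that it contains a rational point $w$. Then $\phi_x(w)$ is a point of $X(\mathbb Q)$ lying in every $W_p$. ∎

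## §4 Applications of Theorem 3.1

**Corollary 4.1.** *Let $N\ge5$ and $n\in\mathbb Q$, and let $U\subset\mathbb A^N$ be defined by $x_1^3+\dots+x_N^3=n$. Then $U(\mathbb Q)$ is dense in $U(\mathbf A_f)$. In particular, if $n\in\mathbb Z$, then $U(\mathbb Z)$ is dense in $\prod_pU(\mathbb Z_p)$.*

*Proof.* Let $W_p\subset U(\mathbb Q_p)$ be nonempty open sets, equal to $U(\mathbb Z_p)$ outside a finite set $S$ containing 2 and 3.

First let $N=5$. By Theorem 2.1, we may permute the coordinates, at all primes simultaneously, so that $W_3$ contains an accessible point. At the other primes all points are accessible. So Theorem 3.1 applies.

Now let $N>5$. Each $W_p$ contains a point with $x_1\neq0$, and near such a point the projection to $(x_6,\dots,x_N)$ is open. So we can fix rational values of $x_6,\dots,x_N$, integral outside $S$, over which every $W_p$ with $p\in S$ has a point. The remaining equation in five variables has $\mathbb Z_p$-points for $p\notin S$, by the identity

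$$6m=(m+1)^3+(m-1)^3-2m^3. \tag{$*$}$$

The case $N=5$ finishes the proof. ∎

**Corollary 4.2.** *Let $N\ge5$ and $M\geq1$. Let $n,r_1,\dots,r_N$ be integers with $\gcd(r_1,\dots,r_N,M)=1$ and $\sum r_i^3\equiv n\pmod{3M}$. Then there are integers $x_i\equiv r_i\pmod M$ with $\sum x_i^3=n$.*

*Proof.* By Corollary 4.1, it suffices to solve the problem in each $\mathbb Z_p$. If $p\nmid M$, we use $(*)$ with $6m=n-n^3$.

If $p\mid M$, we may assume $p\nmid r_1$. We have

$$(r_1+Mz)^3=r_1^3+3M\bigl(r_1^2z+Mr_1z^2+\tfrac13M^2z^3\bigr).$$

The polynomial in parentheses lies in $\mathbb Z_p[z]$ and is congruent to $r_1^2z$ modulo $p$. So it takes every value in $\mathbb Z_p$, and we obtain a solution by changing $r_1$ alone. ∎

**Corollary 4.3.** *Let $P\in\mathbb Z[t]$ have degree 3. Then every residue class contains infinitely many integers $t$ for which $P(t)$ is a sum of four integer cubes. In particular, for every integer $M\ne0$, every integer is of the form*

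$$x_1^3+x_2^3+x_3^3+x_4^3+Mt^3,\qquad x_1,\dots,x_4,t\in\mathbb Z .$$

*Proof.* By Theorem 3.1, it suffices to show that every $t\in\mathbb Z_p$ is the $t$-coordinate of an accessible point of $X(\mathbb Z_p)$. For then the integers $t$ in question are dense in $\prod_p\mathbb Z_p$.

The equation $2a^3+x_3^3+x_4^3=P(t)$ has a solution in $\mathbb Z_p$ with $(x_3,x_4)\ne(0,0)$. For $p\ge5$, this follows from $(*)$. For $p=2$, it holds because every unit is a cube. For $p=3$, choose $a,x_4\in\{0,\pm1\}$ with $P(t)-2a^3-x_4^3\equiv\pm1\pmod9$; such a number is a cube in $\mathbb Z_3$.

By the implicit function theorem, we may move the solution slightly so that $a\ne0$, keeping $t$ fixed. We obtain an integral point $x$ of $X^\circ$ with $u=0$. It is accessible, since $q_x(w)=-1$ and $\phi_x(w)=x$ for $\eta=1$, $\xi=0$.

The last assertion is the case $P(t)=n-Mt^3$. ∎

*Remark.* The construction of §1 also makes sense for $x_1^3+\dots+x_4^3=n$. But then $T_x$ has dimension 2, the quadric $V$ is an affine conic, and Proposition 3.3 has no analog. The sum of four cubes problem for $n\equiv\pm4\pmod9$ remains open.

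## References

[BKW] J. Brüdern, K. Kawada and T. D. Wooley, *Additive representation in thin sequences, I: Waring's problem for cubes*, Ann. Sci. École Norm. Sup. (4) **34** (2001), 471–501; *IV: Lower bound methods*, Q. J. Math. **52** (2001), 423–436.

[Ca] J. W. S. Cassels, *A note on the Diophantine equation $x^3+y^3+z^3=3$*, Math. Comp. **44** (1985), 265–266.

[CH] J.-L. Colliot-Thélène and D. Harari, *Approximation forte en famille*, J. reine angew. Math. **710** (2016), 173–198.

[CSS] J.-L. Colliot-Thélène, J.-J. Sansuc and P. Swinnerton-Dyer, *Intersections of two quadrics and Châtelet surfaces, I*, J. reine angew. Math. **373** (1987), 37–107; *II*, ibid. **374** (1987), 72–168.

[CW] J.-L. Colliot-Thélène and O. Wittenberg, *Groupe de Brauer et points entiers de deux familles de surfaces cubiques affines*, Amer. J. Math. **134** (2012), 1303–1327.

[CX] J.-L. Colliot-Thélène and F. Xu, *Brauer–Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms*, Compos. Math. **145** (2009), 309–363.

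[CZ] Q. Chen and Y. Zhu, *Strong approximation over function fields*, J. Algebraic Geom. **27** (2018), 703–725.

[D] V. A. Dem'yanenko, *Sums of four cubes*, Izv. Vyssh. Uchebn. Zaved. Mat. (1966), no. 5, 64–69.

[G] F. Gundlach, *Integral Brauer–Manin obstructions for sums of two squares and a power*, J. Lond. Math. Soc. (2) **88** (2013), 599–618.

[GA] B. Grechuk and J. Agbanwa, *On the polynomial values represented by binary quadratic forms*, preprint, arXiv:2607.06627 (2026).

[LW] S. Lang and A. Weil, *Number of points of varieties in finite fields*, Amer. J. Math. **76** (1954), 819–827.

[Ma] Yu. I. Manin, *Cubic Forms: Algebra, Geometry, Arithmetic*, 2nd ed., North-Holland, 1986.

[Mo] L. J. Mordell, *On cubic equations $z^2=f(x,y)$ with an infinity of integer solutions*, Proc. Amer. Math. Soc. **3** (1952), 210–217.

[STV] C. Salgado, D. Testa and A. Várilly-Alvarado, *On the unirationality of del Pezzo surfaces of degree two*, J. Lond. Math. Soc. (2) **90** (2014), 121–139.

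[Va] R. C. Vaughan, *On Waring's problem for cubes*, J. reine angew. Math. **365** (1986), 122–170; *II*, J. London Math. Soc. (2) **39** (1989), 205–218.

[Vi] M.-F. Vignéras, *Arithmétique des algèbres de quaternions*, Lecture Notes in Math. **800**, Springer, 1980.
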